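\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\core}{\operatorname{Core}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rwe}{h_{RW}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Entropy realization by IRSs and by quotients]{Full realization of Furstenberg entropy by invariant random subgroups and by quotient groups}
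\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every generating probability measure of finite entropy on a free group, we show that each number between zero and the random walk entropy is the Furstenberg entropy of an ergodic stationary action. No moment condition is needed. The actions are Poisson bundles over intersectional invariant random subgroups.

When the measure has a finite first moment, each such number is even the random walk entropy of a quotient group. This holds for virtually free groups as well, and proves a conjecture of Ron-George and Yadin. Both results extend to all cubulated hyperbolic groups, including surface groups and closed hyperbolic $3$-manifold groups.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the set of values taken by the Furstenberg entropy on the ergodic stationary actions of a group. We begin with the definitions.

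Let $\mu$ be a probability measure on a countable group $G$. Unless stated otherwise, $\mu$ has finite Shannon entropy and is \define{generating}, meaning that every element of $G$ is a product of elements of its support. An action on a standard probability space $(X,\nu)$ is \define{stationary} if $\mu*\nu=\nu$. Its \define{Furstenberg entropy} is
$$h_\mu(X,\nu)=-\sum_g\mu(g)\int_X\log\frac{dg^{-1}\nu}{d\nu}\,d\nu .$$
This number lies between $0$ and the \define{random walk entropy} $\rwe(G,\mu)=\lim_n H(\mu^n)/n$, and the Poisson boundary attains the upper bound \cite{KV}. One says that $(G,\mu)$ admits a \define{full realization} if ergodic stationary actions attain all the values in between.

An \define{invariant random subgroup} (IRS) is a conjugation invariant probability measure on the space of subgroups of $G$. Every ergodic IRS gives an ergodic stationary action, its Poisson bundle \cite{Bowen}. For the point mass at a normal subgroup $N$, this action is the Poisson boundary of $(G/N,\bar\mu)$, where $\bar\mu$ is the projected measure. We use the following terminology from \cite{RGY}.

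\begin{definition}
The \define{IRS spectrum} $\Ii(G,\mu)$ is the set of Furstenberg entropies of Poisson bundles over ergodic IRSs. The \define{normal spectrum} is $\Nn(G,\mu)=\{\rwe(G/N,\bar\mu):N\lhd G\}$.
\end{definition}

Thus $\Nn(G,\mu)\subset\Ii(G,\mu)\subset[0,\rwe(G,\mu)]$. Hartman and Yadin \cite{HY} proved that the IRS spectrum is the whole interval for finitely supported measures on free groups, and suggested that finite entropy might suffice. Brieussel and Zheng \cite{BZ} obtained full realization on free groups of finite rank under finite entropy together with a finite logarithmic moment. Our first result removes the moment condition.

\begin{theorem}\label{thm:irs}
Let $G$ be the free group $\F_r$, $2\le r\le\infty$, or more generally a countable group with a finite index subgroup of the form $A*\Z$. For every generating probability measure $\mu$ of finite entropy on $G$,
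$$\Ii(G,\mu)=[0,\rwe(G,\mu)].$$
In particular, $(G,\mu)$ admits a full realization.
\end{theorem}

Our second result shows that, under a first moment condition, the subgroups need not be random.

\begin{theorem}\label{thm:normal}
Let $G$ be a finitely generated virtually free group, and let $\mu$ be a generating probability measure on $G$ with finite first moment. There are normal subgroups $N_\alpha\lhd G$, decreasing in $\alpha\in[0,\rwe(G,\mu)]$, such that
$$\rwe(G/N_\alpha,\bar\mu)=\alpha\qquad\text{for every }\alpha .$$
In particular, $\Nn(G,\mu)=[0,\rwe(G,\mu)]$, and every value in this interval is the Furstenberg entropy of a factor of the Poisson boundary.
\end{theorem}

Ron-George and Yadin \cite[Section 1.2]{RGY} conjectured that the normal spectrum of these groups is full when $\mu$ is symmetric and finitely supported. They noted that it was not known whether $\Nn(\F_r,\mu)$ contains any interval.

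A group is \define{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Cubulated hyperbolic groups include the fundamental groups of closed hyperbolic surfaces and of closed hyperbolic $3$-manifolds \cite{BW}, and finitely presented $C'(1/6)$ groups \cite{Wise}.

\begin{theorem}\label{thm:cube}
Let $G$ be a cubulated hyperbolic group and let $\mu$ be a generating probability measure on $G$. If $\mu$ has finite entropy, the conclusion of Theorem~\ref{thm:irs} holds. If $\mu$ has finite first moment, the conclusion of Theorem~\ref{thm:normal} holds.
\end{theorem}

Hyperbolicity alone would not be enough, since property (T) forces a gap above zero \cite{Nevo}. The assumption of finite entropy cannot be dropped either (Remark~\ref{rem:infinite}). We have not been able to decide whether the first moment in Theorem~\ref{thm:normal} can be replaced by finite entropy; see Remark~\ref{rem:open}.

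\subsection{The constructions}

Consider $\F_2=\langle a,b\rangle$ and the exponent sum $\chi$ of $a$. The kernel of $\chi$ is free on the letters $a^iba^{-i}$. Erase the letters with $|i|>\rho$, and let $K_\rho$ be the kernel of this operation. Random intersections of conjugates of $K_\rho$, as in \cite{HY}, realize all values up to the entropy of the quotient by the normal core of $K_\rho$. The task is to show that this entropy tends to $\rwe(\F_2,\mu)$ as $\rho\to\infty$.

Without a moment condition we have no control over the effect of long steps. We use independence instead. The word written after time $k$ depends on the first $k$ steps only through one integer, the value of $\chi$ at time $k$. Since $\Z$ is Liouville, this integer says almost nothing about the steps just before time $k$. So the later word is unlikely to cancel much of the earlier one. This leads to Theorem~\ref{thm:irs}.

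For Theorem~\ref{thm:normal} we prove a splitting statement (Proposition~\ref{prop:split}): there are finitely many virtually free quotients, each of small entropy, whose diagonal product has nearly full entropy. These quotients are covers of lamplighter groups in which only nearby lamps commute. Each lamp stores a word as above, reduced modulo a prime. One prime retains little information, but many primes together determine the word.

Since the pieces are virtually free, they can be split again, indefinitely. Each splitting only adds relations. This matters because entropy, although discontinuous on the space of subgroups, is continuous along increasing chains of normal subgroups.

\subsection{Related results}

Full realization was first proved by Bowen \cite{Bowen}, for the simple random walk on $\F_r$. Hartman and Tamuz \cite{HT} ruled out a gap at zero for virtually free groups under a first moment condition. Ron-George and Yadin \cite{RGY} proved that these groups have full IRS spectrum for symmetric measures with finite second moment. Besides the result quoted above, Brieussel and Zheng \cite{BZ} determined the possible entropies for lattices in $\SL_d(\mathbb R)$ with suitable Furstenberg discretization measures. See also \cite{BO} on continuity of the entropy of Poisson bundles.

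The closest predecessor of Theorem~\ref{thm:normal} is due to Tamuz and Zheng \cite{TZ}. Under the same moment condition, they showed that $\Nn(\F_r,\mu)$ has no isolated points except possibly its maximum, and observed that it would be full if it were closed. We follow them in using diagonal products with groups of small entropy. Kassabov and Pak \cite{KP} obtained uncountably many entropy values.

The idea of bounding entropy from below by recovering the boundary point of the walk appears in \cite{HY} and \cite{BZ}. To use it without moments we rely on the identification of the Poisson boundary by Chawla, Forghani, Frisch and Tiozzo \cite{CFFT}. Distinguishing words by reducing matrices modulo small primes goes back to Lipton and Zalcstein \cite{LZ}.

\section{Preliminaries}

\subsection{Random walk entropy}

Let $U_1,U_2,\ldots$ be independent with law $\mu$, and let $Z_n=U_1\cdots U_n$. We write $H$ for Shannon entropy and $I$ for mutual information. Recall that $H(Y)\le\E[-\log\omega(Y)]$ for every sub-probability measure $\omega$. In particular, $H(Y)$ is at most the expected length of any prefix-free binary description of $Y$. On a finitely generated group with word length $|\cdot|$, a finite first moment means $\E|U_1|<\infty$, and it implies finite entropy.

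For $K\le G$ put $K^g=g^{-1}Kg$, $\core_G(K)=\bigcap_gK^g$ and $H_n(K)=H(KZ_n)$. For subgroups $K\le K'$ and $P$ we have
\begin{equation}\label{eq:sub}
0\le H_n(P\cap K)-H_n(P\cap K')\le H_n(K)-H_n(K').
\end{equation}
Indeed, the two differences are $H(KZ_n\mid K'Z_n,PZ_n)$ and $H(KZ_n\mid K'Z_n)$.

\begin{theorem}[Bowen \cite{Bowen}]\label{thm:bowen}
The Poisson bundle over an IRS $\lambda$ has Furstenberg entropy
$$h(\lambda)=\lim_n\frac1n\int H_n\,d\lambda=\inf_n\frac1n\int H_n\,d\lambda ,$$
and it is ergodic if $\lambda$ is.
\end{theorem}

For $N\lhd G$ we write $h(N)=h(\delta_N)=\rwe(G/N,\bar\mu)$. By dominated convergence, each $H_n$ is a bounded continuous function on the space of subgroups, with the topology of pointwise convergence. Hence $h$ is upper semi-continuous in the weak* topology. If $\mathcal C$ is a non-empty chain of normal subgroups, its union is the limit of an increasing sequence in $\mathcal C$. Semi-continuity and monotonicity therefore give
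\begin{equation}\label{eq:chain}
h\Big(\bigcup_{N\in\mathcal C}N\Big)=\inf_{N\in\mathcal C}h(N).
\end{equation}

We also use the following facts from \cite{KV}. For normal $N$, the numbers $I(U_1;NZ_n)=H_n(N)-H_{n-1}(N)$ decrease to $h(N)$. The random walk entropy is zero on virtually abelian groups, and positive on non-amenable groups.

\subsection{Finite index subgroups}

Let $R\le G$ have finite index. The \define{hitting measure} $\mu_R$ is the law of the walk at its first return to $R$. For $K\lhd R$ put $h_R(K)=\rwe(R/K,\bar\mu_R)$. We need the following form of the Abramov formula of \cite{HLT}, in which $K$ need not be normal in $G$.

\begin{lemma}\label{lem:abramov}
The measure $\mu_R$ is generating and has finite entropy. It has finite first moment if $\mu$ does. For $K\lhd R$ and $g\in G$,
$$\lim_n\frac1nH_n(K^g)=\frac{h_R(K)}{[G:R]} .$$
\end{lemma}

\begin{proof}
The walk on $R\backslash G$ is irreducible and preserves the uniform measure. So hitting times have finite mean, and the mean return time to $R$ is $m=[G:R]$. Cutting paths at their visits to $R$ shows that $\mu_R$ is generating. Wald's identity, applied to $-\log\mu(U_i)$ and to $|U_i|$, gives the claims on entropy and moments.

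Let $T_0<T_1<\cdots$ be the times $n\ge0$ at which $gZ_n\in R$. Then $gZ_{T_j}$ is the product of $gZ_{T_0}$, which has finite entropy by Wald's identity, and an independent $\mu_R$-walk of $j$ steps. Hence $H(KgZ_{T_j})/j\to h_R(K)$.

Take $j=\lfloor n/m\rfloor$. Given $Y=Z_{T_j}^{-1}Z_n$, the cosets $KgZ_{T_j}$ and $K^gZ_n$ determine each other, so it suffices to show that $H(Y)=o(n)$. Now $Y$ is determined by the order of the times $n,T_j$ and the list of steps between them. Give a list $(u_1,\ldots,u_s)$ the weight $2^{-s-1}\prod\mu(u_i)$, and put $V_n=\sum_{i\le n}\log(2/\mu(U_i))$. We obtain
$$H(Y)\le\log4+\E|V_{T_j}-V_n| .$$
By Wald's identity and the law of large numbers, $V_{T_j}/n$ and $V_n/n$ both converge in $L^1$ to $\E V_1$.
\end{proof}

Let $K\le K'$ be normal subgroups of $R$, and let $P\lhd G$. The core of $K'$ is the intersection of $[G:R]$ conjugates. Replace them one at a time by the corresponding conjugates of $K$. By \eqref{eq:sub} and Lemma~\ref{lem:abramov},
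\begin{equation}\label{eq:core}
0\le h(P\cap\core_G(K))-h(P\cap\core_G(K'))\le h_R(K)-h_R(K').
\end{equation}
Since $\core_G(R)$ has finite index, the case $K'=R$ reads
\begin{equation}\label{eq:core2}
h(P)\le h(P\cap\core_G(K))\le h(P)+h_R(K).
\end{equation}

\subsection{Hyperbolic boundaries}\label{sec:boundary}

A countable group $\Gamma$ is \define{acylindrically hyperbolic} if it has a non-elementary action, with a loxodromic WPD element, on a countable connected hyperbolic graph $X$; see \cite{Osin}. We need only two examples. One is a non-elementary hyperbolic group acting on its Cayley graph. The other is a group, not virtually cyclic, acting on a countable tree with unbounded orbits so that all sufficiently long segments have trivial pointwise stabilizer \cite{MO,Osin}.

Fix a vertex $o$, and write $(x\cdot y)$ for the Gromov product at $o$. There is a constant $\delta_X$ with $(x\cdot z)\ge\min\{(x\cdot y),(y\cdot z)\}-\delta_X$ for all $x,y,z$. The space $X\cup\partial X$ is separable and metrizable, and $x_n\to\xi\in\partial X$ exactly when $(x_n\cdot\xi)\to\infty$. We fix a compatible metric on it.

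\begin{theorem}[Maher--Tiozzo \cite{MT}; Chawla--Forghani--Frisch--Tiozzo \cite{CFFT}]\label{thm:boundary}
Let $\Gamma$ act on $X$ as above, and let $\mu$ be a generating measure of finite entropy on $\Gamma$. Then $Z_no$ converges almost surely to a point $\xi\in\partial X$. The law of $\xi$ has no atoms, and $\partial X$ with this law is the Poisson boundary. In particular, $I(U_1;\xi)=\rwe(\Gamma,\mu)$.
\end{theorem}

We say that two random points $\zeta,\xi$ of a metric space are \define{$\eps$-close} if $\Pr[\operatorname{dist}(\zeta,\xi)>\eps]\le\eps$. All our lower bounds on entropy come from the next lemma.

\begin{lemma}\label{lem:criterion}
Let $\xi$ be a random point of a separable metric space with $I(U_1;\xi)=\rwe(\Gamma,\mu)$. For every $\delta>0$ there is $\eps>0$ with the following property. If $N\lhd\Gamma$, and for every large $m$ some function of $NZ_m$ is $\eps$-close to $\xi$, then $h(N)>\rwe(\Gamma,\mu)-\delta$.
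\end{lemma}

\begin{proof}
Mutual information is lower semi-continuous under convergence of joint laws. So there is $\eps>0$ such that $I(U_1;\zeta)\ge I(U_1;\xi)-\delta/2$ whenever $\zeta$ is $\eps$-close to $\xi$. If $\zeta$ is a function of $NZ_m$, then $I(U_1;NZ_m)\ge I(U_1;\zeta)$. Let $m\to\infty$.
\end{proof}

\section{Realization by intersectional IRSs}

\subsection{Continuity of the entropy}

The following is a relative version of \cite[Proposition 3.3]{HY}, proved by the same coupling. It does not require the entropy to vanish at the lower endpoint.

\begin{lemma}\label{lem:percolation}
Let $G$ act transitively, on the right, on an infinite set $\Omega$. Let $(K_\theta)_{\theta\in\Omega}$ be subgroups with $K_{\theta g}=(K_\theta)^g$. Suppose that each element of $P\lhd G$ lies in $K_\theta$ for all but finitely many $\theta$. Then
$$\Big[h(P),\ h\Big(P\cap\bigcap_{\theta}K_\theta\Big)\Big]\subset\Ii(G,\mu).$$
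\end{lemma}

\begin{proof}
For $\Theta\subset\Omega$ let $P_\Theta=P\cap\bigcap_{\theta\in\Theta}K_\theta$. Let $\lambda_p$ be the law of $P_\Theta$ when each point belongs to $\Theta$ independently with probability $p\in[0,1]$. It is a factor of an ergodic Bernoulli action, hence an ergodic IRS. We show that $p\mapsto h(\lambda_p)$ is continuous.

Using independent uniform labels on $\Omega$, write a Bernoulli set of parameter $p+\eps$ as $\Theta\cup\Theta'$, where $\Theta$ and $\Theta'$ are Bernoulli sets of parameters $p$ and $\eps$. By \eqref{eq:sub},
$$0\le H_n(P_{\Theta\cup\Theta'})-H_n(P_\Theta)\le H_n(P_{\Theta'})-H_n(P).$$
Hence $0\le h(\lambda_{p+\eps})-h(\lambda_p)\le h(\lambda_\eps)-h(P)$. The assumption on $P$ gives $\lambda_\eps\to\delta_P$ as $\eps\to0$. By upper semi-continuity, the right-hand side tends to $0$.
\end{proof}

\subsection{Fixing the boundary point}

Let $\Gamma,\mu,X,\xi$ be as in Theorem~\ref{thm:boundary}. Let $\chi:\Gamma\to\Z$ be a homomorphism, and put $S_n=\chi(Z_n)$. The next lemma takes the place of the fixing estimates in \cite{HY}.

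\begin{lemma}\label{lem:fix}
Given $\eps>0$, the following holds for all large $k$. If $W$ is any $\Gamma$-valued measurable function of $(S_k,U_{k+1},U_{k+2},\ldots)$, then $Z_kWo$ is $\eps$-close to $\xi$.
\end{lemma}

\begin{proof}
Choose such a variable $W_k$ for each $k$. It suffices to show that $Z_kW_ko\to\xi$ in probability. We know that $Z_ko\to\xi$, and
$$(Z_ko\cdot Z_kW_ko)=d(o,Z_ko)-(Z_k^{-1}o\cdot W_ko).$$
So it is enough to prove
\begin{equation}\label{eq:tight}
\lim_{D\to\infty}\limsup_{k\to\infty}\Pr[(Z_k^{-1}o\cdot W_ko)>D]=0 .
\end{equation}

Let $Y_{k,s}=U_k^{-1}\cdots U_{k-s+1}^{-1}$, so that $Y_{k,k}=Z_k^{-1}$. The sequence $(Y_{k,s})_{s\le k}$ is distributed as the reflected walk $(\check Z_s)_{s\le k}$, to which Theorem~\ref{thm:boundary} also applies. By hyperbolicity, the probability in \eqref{eq:tight} is at most
\begin{equation}\label{eq:two}
\Pr[(\check Z_so\cdot\check Z_ko)\le D]+\Pr[(Y_{k,s}o\cdot W_ko)>D-\delta_X].
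\end{equation}
For fixed $s$ we have
$$I(Y_{k,s};W_k)\le I(U_{k-s+1},\ldots,U_k;S_k)=H(S_k)-H(S_{k-s})\xrightarrow{k\to\infty}0 ,$$
because $\Z$ has zero random walk entropy. By Pinsker's inequality, the total variation distance between the law of $(Y_{k,s},W_k)$ and the product of its marginals tends to $0$. So the upper limit in $k$ of the second term in \eqref{eq:two} is at most
$$\sup_{y\in X}\Pr[(\check Z_so\cdot y)>D-\delta_X]\le\Pr[(\check Z_so\cdot\check Z'_so)>D-2\delta_X]^{1/2},$$
where $\check Z'$ is an independent copy of $\check Z$.

Now let $k\to\infty$, then $s\to\infty$, and then $D\to\infty$. The first term in \eqref{eq:two} tends to $0$ because $\check Z_so$ converges to the boundary. The second tends to $0$ because the limit points of $\check Z$ and $\check Z'$ are almost surely distinct.
\end{proof}

\subsection{Windows}\label{sec:windows}

Suppose now that
$$\Gamma=\langle A,a\mid aba^{-1}=\phi(b),\ b\in B\rangle$$
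is an HNN extension, and that there is a retraction $\tau:\Gamma\to B$. The basic example is $A*\Z$, where $B$ is trivial. Define $\chi$ by $\chi(a)=1$ and $\chi(A)=0$, and let $\Gamma_0=\ker\chi$. Put
$$\tilde Z_m=Z_ma^{-S_m}\in\Gamma_0,\qquad \tilde Z_{k,m}=\tilde Z_k^{-1}\tilde Z_m=a^{S_k}U_{k+1}\cdots U_ma^{-S_m}.$$
Note that $\tilde Z_{k,m}$ is a function of $S_k,U_{k+1},\ldots,U_m$.

The group $\Gamma_0$ is the amalgam of the groups $A_i=a^iAa^{-i}$ along a line, where $A_{i-1}$ and $A_i$ are glued over $B_i=a^iBa^{-i}$ \cite{Serre}. The map $\tau_i(g)=a^i\tau(a^{-i}ga^i)a^{-i}$ retracts $\Gamma$ onto $B_i$ and has the same kernel as $\tau$. For an integer $\rho\ge0$, define the \define{window map} $\psi_\rho:\Gamma_0\to\Gamma_0$ by
$$\psi_\rho|_{A_i}=\begin{cases}\tau_{-\rho}&i<-\rho,\\ \mathrm{id}&|i|\le\rho,\\ \tau_{\rho+1}&i>\rho.\end{cases}$$
These maps agree on the amalgamated subgroups, so $\psi_\rho$ is a homomorphism.

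\begin{prop}\label{prop:window}
Suppose that $\Gamma$ is acylindrically hyperbolic, and let $K_\rho=\ker\psi_\rho$.
\begin{enumerate}
\item Each $g\in\Gamma_0\cap\ker\tau$ satisfies $a^iga^{-i}\in K_\rho$ for all but finitely many $i$.
\item For every generating $\mu$ of finite entropy, $h(\core_\Gamma(K_\rho))\to\rwe(\Gamma,\mu)$ as $\rho\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
For large $|i|$, the element $a^iga^{-i}$ lies in $\langle A_j:j>\rho\rangle$ or in $\langle A_j:j<-\rho\rangle$. It also lies in $\ker\tau$. This gives (1).

For (2), let $\eps>0$, and fix $k$ as in Lemma~\ref{lem:fix} for $\eps/2$. If $\rho$ is large, then $\psi_\rho(\tilde Z_k)=\tilde Z_k$ with probability at least $1-\eps/2$. On this event, for $m\ge k$,
$$\psi_\rho(\tilde Z_m)=Z_kW,\qquad W=a^{-S_k}\psi_\rho(\tilde Z_{k,m}).$$
By Lemma~\ref{lem:fix}, $\psi_\rho(\tilde Z_m)o$ is $\eps$-close to $\xi$. It is a function of $K_\rho Z_m$, and hence of $\core_\Gamma(K_\rho)Z_m$. Apply Lemma~\ref{lem:criterion}.
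\end{proof}

\subsection{Applications to entropy realization}

The following property is designed to pass through finite index subgroups and through induction.

\begin{definition}
A countable group $\Gamma$ is \define{interpolating} if the following holds for every countable group $G$ and generating $\mu$ of finite entropy. Whenever $R\le G$ has finite index, $K\lhd R$, $R/K\cong\Gamma$ and $P\lhd G$, we have
$$[h(P),\,h(P\cap\core_G(K))]\subset\Ii(G,\mu).$$
\end{definition}

Taking $P=R=G=\Gamma$ and $K=\{1\}$, we see that an interpolating group has full IRS spectrum for every generating measure of finite entropy.

\begin{prop}\label{prop:interp}
The following groups are interpolating:
\begin{enumerate}
\item virtually abelian groups, including finite groups;
\item groups with an interpolating subgroup of finite index;
\item acylindrically hyperbolic groups $\Gamma$ that are HNN extensions over an interpolating subgroup $B$ which is a retract of $\Gamma$.
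\end{enumerate}
\end{prop}

\begin{proof}
In (1) the interval is the single point $h(P)$, by \eqref{eq:core2}. For (2), replace $R$ by the preimage of the finite index subgroup.

For (3), let $K'$, $R_0$ and $\hat K_\rho$ be the preimages in $R$ of $\ker\tau$, $\Gamma_0$ and $K_\rho$. Put
$$P'=P\cap\core_G(K')\cap\core_G(R_0).$$
Since $R/R_0\cong\Z$, \eqref{eq:core2} gives $h(P')=h(P\cap\core_G(K'))$. Since $R/K'\cong B$ is interpolating, it follows that $[h(P),h(P')]\subset\Ii(G,\mu)$.

As $\hat K_\rho\lhd R_0$, its conjugates can be indexed by the infinite set $\Omega=R_0\backslash G$. Lift $a$ to $R$. The points of $\Omega$ are the cosets $R_0a^ig$, where $i\in\Z$ and $g$ runs over a finite set of representatives of $R\backslash G$. If $x\in P'$, then $gxg^{-1}\in K'\cap R_0$. By Proposition~\ref{prop:window}(1), $x$ lies in the conjugate indexed by $R_0a^ig$ for all but finitely many $i$. Lemma~\ref{lem:percolation} now gives
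$$[h(P'),\,h(P'\cap\core_G(\hat K_\rho))]\subset\Ii(G,\mu).$$
Finally, $P\cap\core_G(K)=P'\cap\core_G(K)$. By \eqref{eq:core} and Proposition~\ref{prop:window}(2), applied to $(\Gamma,\bar\mu_R)$,
$$0\le h(P\cap\core_G(K))-h(P'\cap\core_G(\hat K_\rho))\le h_R(K)-h_R(\core_R(\hat K_\rho))\xrightarrow{\rho\to\infty}0 .$$
This covers the required interval except possibly its upper endpoint, which is attained by a normal subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irs}]
If $A$ is non-trivial, $A*\Z$ is an HNN extension over the trivial group, and its action on the Bass--Serre tree shows that it is acylindrically hyperbolic. If $A$ is trivial, $A*\Z$ is abelian. In both cases $G$ is interpolating by Proposition~\ref{prop:interp}.
\end{proof}

\begin{remark}\label{rem:infinite}
Without finite entropy, intermediate values may all be missing. Let $\mu_0$ be the simple random walk measure on $\F_2$, and consider the subordinated measure $\mu=\sum_{k\ge1}c_k\mu_0^k$, where $\sum c_kz^k=1-\sqrt{1-z}$. Then $(\delta_1-\mu)*(\delta_1-\mu)=\delta_1-\mu_0$, so $\mu$ and $\mu_0$ have the same stationary actions. For each of them $h_\mu=\sum_kkc_kh_{\mu_0}$. Since $\sum kc_k=\infty$, the values taken by $h_\mu$ are exactly $0$ and $\infty$.
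\end{remark}

\section{Realization by normal subgroups}

The main work in this section is the proof of the following splitting statement.

\begin{prop}\label{prop:split}
Let $F$ be a free group of finite rank $r\ge2$, and let $\mu$ be a generating measure on $F$ with finite first moment. Suppose that $\E\chi(U_1)=0$ for some surjective homomorphism $\chi:F\to\Z$. Then for every $\delta>0$ there is a finite family $(N_p)_{p\in\Pp}$ of normal subgroups such that each $F/N_p$ is virtually free,
$$h(N_p)<\delta\quad\text{for all }p,\qquad\text{and}\qquad h\Big(\bigcap_{p\in\Pp}N_p\Big)>\rwe(F,\mu)-\delta .$$
\end{prop}

We construct the subgroups in Section~\ref{sec:quotients}, and prove the two estimates in Sections~\ref{sec:upper} and~\ref{sec:lower}. Theorem~\ref{thm:normal} is deduced in Section~\ref{sec:full}.

\subsection{The walk on the levels}

Choose a basis $a,b_1,\ldots,b_{r-1}$ with $\chi(a)=1$ and $\chi(b_l)=0$. This is possible because $\mathrm{Aut}(F)$ maps onto $\mathrm{GL}_r(\Z)$. We use the notation of Section~\ref{sec:windows}, with $B$ trivial, $X$ the Cayley tree of this basis, and $o=1$.

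The group $F_0=\ker\chi$ is free on the elements $a^ib_la^{-i}$. We call these elements and their inverses \define{letters of level $i$}. For $J\subset\Z$, let $F_J$ be generated by the letters with levels in $J$. The map $\psi_\rho$ erases all letters with levels outside $[-\rho,\rho]$. The reduced word of $U_m$ expresses $\tilde Z_{m-1,m}$ as a product of at most $|U_m|$ letters, with levels within distance $|U_m|$ of $S_{m-1}$. We say that step $m$ \define{writes} these letters.

The walk $(S_m)$ is centered and non-constant. Hence it is recurrent, and $\max_x\Pr[S_m=x]=O(m^{-1/2})$; see \cite{Spitzer}. Let $\gamma(t)=\sum_{m=0}^t\Pr[S_m=0]$, so that $\gamma(t)\to\infty$. The strong Markov property at the first visit to $x$ gives
\begin{equation}\label{eq:green}
\sum_{m=0}^t\Pr[S_m=x]\le\gamma(t),\qquad \E\,\#\{S_0,\ldots,S_{t-1}\}\le\frac{2t}{\gamma(t)} .
\end{equation}
For the second bound, note that a site reached before time $t$ is visited on average at least $\gamma(t)$ times before time $2t$.

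Let $\beta:F\to\Z$ be the exponent sum of $b_1$. For positive integers $j,q$ put
$$\kappa(j,q)=\sum_{x\in\Z}\ \max_{v}\ \Pr[\chi(Z_j)=x,\ \beta(Z_j)\equiv v\bmod q].$$
This is the best probability of guessing $\beta(Z_j)$ modulo $q$ from $\chi(Z_j)$.

\begin{lemma}\label{lem:levels}
We have $\inf_{j,q}\kappa(j,q)=0$. Also, there is an infinite set $\mathcal S\subset\mathbb N$ along which $\log\gamma(t^5)/\gamma(t)\to0$.
\end{lemma}

\begin{proof}
Since $\mu$ is generating, there are $s$ and a positive power $g$ of $b_1$ with $\mu^s(1),\mu^s(g)>0$. Take $j=si$, and write $Z_j$ as a product of $i$ blocks of $s$ steps. Condition on which blocks have their product in $\{1,g\}$, and on the products of the other blocks. This determines $\chi(Z_j)$. The variable $\beta(Z_j)$ is then a constant plus $\beta(g)$ times a binomial variable. Its success probability is a fixed number in $(0,1)$, and its number of trials tends to infinity in probability as $i\to\infty$. If $q>i\beta(g)$, different binomial values give different residues. So $\kappa(j,q)$ is at most the expected largest atom of the binomial law, which tends to $0$.

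If the second claim fails, there is $c>0$ with $\gamma(t^5)\ge e^{c\gamma(t)}\ge\gamma(t)^6$ for all large $t$. Iterating from a large $t$ gives $\gamma(t)^{6^i}\le\gamma(t^{5^i})\le t^{5^i}+1$ for all $i$. This is impossible, since $\gamma(t)>1$.
\end{proof}

\subsection{The quotients}\label{sec:quotients}

Fix $\delta>0$, and let $\eps$ be given by Lemma~\ref{lem:criterion}. We make the following choices once and for all:
\begin{itemize}
\item $k$ as in Lemma~\ref{lem:fix} for $\eps/4$;
\item $\rho$ such that $L=F_{[-\rho,\rho]}$ satisfies $\Pr[\tilde Z_k\notin L]\le\eps/4$;
\item $j$ and $q$ such that $\kappa(j,q)\le\eps/40$.
\end{itemize}
Write $\|y\|$ for the length of $y\in L$ as a word in letters. Embed the free group $L$ in $\SL_2(\Z)$, and let $\pi_p:L\to\SL_2(\Z/p)$ be reduction modulo a prime $p$. The entries of $y$ are at most exponential in $\|y\|$, and a non-zero integer $x$ has at most $\log_2|x|$ prime divisors. So there is an integer $c\ge1$ with
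\begin{equation}\label{eq:primes}
\#\{p:\pi_p(y)=1\}\le c\|y\|\qquad\text{for all }1\ne y\in L .
\end{equation}

The remaining parameter is a large $t\in\mathcal S$. Set
$$w=t^2,\qquad \ell=\lceil\gamma(t^5)^2\rceil,\qquad \Pp=\{\text{the first }10c\ell\text{ primes}\}.$$
For $p\in\Pp$ let $Q_p=\SL_2(\Z/p)\times\Z/q$. The primes in $\Pp$ are at most polynomial in $\ell$, so by the choice of $\mathcal S$,
\begin{equation}\label{eq:lampsize}
\max_{p\in\Pp}\log|Q_p|=o(\gamma(t)).
\end{equation}

Define $\varphi_p:L\to Q_p$ to have first coordinate $\pi_p$, and second coordinate the exponent sum modulo $q$ of the level $0$ letter $b_1$. The \define{lamp at $i$} of an element $g\in F_0$ is $\varphi_p\psi_\rho(a^{-i}ga^i)\in Q_p$. Let $M_p$ consist of the elements of $F_0$ all of whose lamps are trivial. This is a normal subgroup of $F$. We define
$$N_p=\text{the normal closure in $F$ of }M_p\cap F_{[-w,w]} .$$

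\begin{lemma}\label{lem:vfree}
The group $F/N_p$ is virtually free.
\end{lemma}

\begin{proof}
An element of $F_{[-w,w]}$ has trivial lamps at all $|i|>w+\rho$. Thus the group $F_{[-w,w]}/(M_p\cap F_{[-w,w]})$ is finite. Now $F$ is the HNN extension of $F_{[-w,w]}$ in which $a$ conjugates $F_{[-w,w-1]}$ onto $F_{[-w+1,w]}$. Since $M_p\lhd F$, this conjugation induces an isomorphism between the images of these two subgroups in the finite group. So $F/N_p$ is an HNN extension of a finite group, and is virtually free \cite[II.2.6]{Serre}.
\end{proof}

\subsection{Each quotient has small entropy}\label{sec:upper}

\begin{lemma}\label{lem:upper}
As $t\to\infty$ in $\mathcal S$, we have $\max_{p\in\Pp}h(N_p)\to0$.
\end{lemma}

\begin{proof}
Since $h(N_p)\le H_t(N_p)/t$, it suffices to give a short description of $N_pZ_t$. Let
$$\Lambda=\sum_{m\le t}|U_m|,\qquad \Delta=\rho+\max_{1\le m\le t}\big(|S_{m-1}|+|U_m|\big).$$
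The variables $\Lambda/t$ are uniformly integrable, and $\Delta\le\rho+\Lambda$. Since $(S_m)$ is centered, $\Delta/t\to0$ almost surely. Hence $\E\Delta=o(t)$ and $\E[\Lambda;\Lambda>w]=o(t)$.

Suppose that $\Lambda\le w$. Then $\tilde Z_t\in F_{[-w,w]}$, so $N_pZ_t$ is determined by $S_t$ and the lamps of $\tilde Z_t$. The lamp at $i$ is $\varphi_p(y_i)$, where $y_i=\psi_\rho(a^{-i}\tilde Z_ta^i)$, and $y_i=1$ for $|i|>\Delta$. Fix an integer $D\ge1$, and let $J$ be the set of integers within distance $D+\rho$ of $\{S_0,\ldots,S_{t-1}\}$. For $i\notin J$, only steps longer than $D$ contribute letters to $y_i$. Each letter contributes to $2\rho+1$ of the words $y_i$, so
$$\sum_{i\notin J}\|y_i\|\le(2\rho+1)\sum_{m\le t}|U_m|\mathbf 1_{\{|U_m|>D\}} .$$

Our description first states whether $\Lambda\le w$. If not, it spells out $Z_t$. If so, it gives $\Delta$ and $S_t$ in unary. Then, for each $|i|\le\Delta$, it states whether $i\in J$, and gives the element $\varphi_p(y_i)\in Q_p$ when $i\in J$ and the word $y_i$ when $i\notin J$. Words are followed by an end marker, so the code is prefix-free. Therefore
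\begin{align*}
H_t(N_p)\le C\Big(&1+\E[\Lambda;\Lambda>w]+\E\Delta\\
&+t\,\E\big[|U_1|;|U_1|>D\big]+\E|J|\cdot\log|Q_p|\Big),
\end{align*}
where $C$ depends only on $r$ and $\rho$. By \eqref{eq:green}, $\E|J|\le(2D+2\rho+1)\cdot2t/\gamma(t)$. By \eqref{eq:lampsize}, the last term is then $o(t)$, uniformly in $p\in\Pp$. Thus
$$\limsup_{t\in\mathcal S}\ \max_{p\in\Pp}h(N_p)\le C\,\E\big[|U_1|;|U_1|>D\big].$$
Let $D\to\infty$.
\end{proof}

\subsection{The quotients together recover the boundary point}\label{sec:lower}

\begin{lemma}\label{lem:lower}
Let $N=\bigcap_{p\in\Pp}N_p$. If $t$ is large, then for every $m\ge t^5+j$ some function of $NZ_m$ is $\eps$-close to $\xi$.
\end{lemma}

The idea is to map $F_0$ to a free product, with one factor for the levels near $0$ and one for the distant levels. A few steps at distant levels insert a syllable that is hard to guess. It is therefore unlikely to be cancelled later, and it protects the first syllable, which approximates $\xi$.

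\begin{proof}
{\bf Step I: what can be read from $NZ_m$.}
Let $n=\rho+2w$. Define a homomorphism $\theta:F_0\to L*\Z/q$ on a letter $x$ of level $i$ by
$$\theta(x)=\begin{cases}x\in L&|i|\le\rho,\\ 1&\rho<|i|\le n,\\ \beta(x)\in\Z/q&|i|>n.\end{cases}$$
Let $\theta_p:F_0\to\SL_2(\Z/p)*\Z/q$ be obtained by applying $\pi_p$ to the first factor.

We claim that $N_p\le\ker\theta_p$. The group $N_p$ is normally generated in $F_0$ by the groups $M_p\cap F_J$, with $J=[i-w,i+w]$ and $i\in\Z$. If $J$ meets $[-\rho,\rho]$, then $J\subset[-n,n]$, so $\theta_p=\pi_p\psi_\rho$ on $F_J$. This is the first coordinate of the lamp at $0$. Otherwise, the restriction of $\theta_p$ to $F_J$ is a sum of second coordinates of lamps. In both cases it is trivial on $M_p\cap F_J$, which proves the claim.

For $x$ in any of these free products, let $f(x)$ be the first syllable of its reduced form if that syllable belongs to the first factor. Otherwise let $f(x)=1$. We need two properties of $f$.
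\begin{enumerate}
\item[(a)] If $u$ belongs to the first factor, then $f(ux)=uf(x)$.
\item[(b)] Given $x$ and $x'$, we have $f(xvx')=f(x)$ for all $v\in\Z/q$ but at most one.
\end{enumerate}
Property (a) is immediate. For (b), write $x=x_0u$ and $x'=u'x_0'$ with $u,u'\in\Z/q$, where $x_0$ does not end, and $x_0'$ does not begin, with a syllable in $\Z/q$. If $uvu'$ is non-trivial, then $x_0(uvu')x_0'$ is reduced, and so $f(xvx')=f(x_0)=f(x)$.

By the claim, the elements
$$z_p=f(\theta_p(\tilde Z_m)),\qquad p\in\Pp,$$
are functions of $NZ_m$.

{\bf Step II: a word close to $\xi$.}
Let $\sigma$ be the first time $s\ge k$ with $|S_s|\ge2n$, and put $y=f(\theta(\tilde Z_\sigma))\in L$. If $\tilde Z_k\in L$, then by (a),
$$y=Z_kW,\qquad W=a^{-S_k}f(\theta(\tilde Z_{k,\sigma})).$$
Here $W$ is a function of $S_k$ and the steps after time $k$. By the choice of $k$ and $\rho$, the element $y$ is $\eps/2$-close to $\xi$. It remains to recover $y$ from $(z_p)_{p\in\Pp}$ with probability at least $1-\eps/2$.

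{\bf Step III: most primes give $\pi_p(y)$.}
Let $\mathcal E$ be the event that the following three conditions hold:
\begin{itemize}
\item $\sigma\le t^5$;
\item the first $t^5$ steps write at most $\ell$ letters with levels in $[-\rho,\rho]$;
\item $|U_{\sigma+1}|+\cdots+|U_{\sigma+j}|<n$.
\end{itemize}
The first fails with probability at most $\Pr[|S_{t^5}|<2n]=O(t^{-1/2})$. By \eqref{eq:green}, the expected number of letters in the second is at most $(2\rho+1)\gamma(t^5)\E|U_1|=o(\ell)$. The sum in the third has a law that does not depend on $t$. Hence $\Pr[\mathcal E]\ge1-\eps/4$ for large $t$.

On $\mathcal E$, the $L$-syllables of $\theta(\tilde Z_\sigma)$ have total length at most $\ell$. In particular, $\|y\|\le\ell$. By \eqref{eq:primes}, at most $c\ell$ primes kill one of these syllables. For every other prime, the reduced form remains reduced modulo $p$, and so
\begin{equation}\label{eq:reduce}
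f(\theta_p(\tilde Z_\sigma))=\pi_p(y).
\end{equation}

Let $V=U_{\sigma+1}\cdots U_{\sigma+j}$, and let $v=\beta(V)\bmod q$. On $\mathcal E$, these $j$ steps write only letters with levels outside $[-n,n]$. Thus
$$\theta_p(\tilde Z_m)=xvx',\qquad x=\theta_p(\tilde Z_\sigma),\quad x'=\theta_p(\tilde Z_{\sigma+j,m}).$$
Condition on the walk up to time $\sigma$, on $\chi(V)$, and on the steps after time $\sigma+j$. When $\sigma\le t^5$, this determines $x$ and $x'$, and hence the exceptional value in (b). The conditional law of $V$ is that of $Z_j$ given the value of $\chi(Z_j)$. Therefore, for each $p$,
$$\Pr\big[\mathcal E\text{ and }z_p\ne f(\theta_p(\tilde Z_\sigma))\big]\le\kappa(j,q)\le\eps/40 .$$
By Markov's inequality, the probability that this happens for more than $c\ell$ of the $10c\ell$ primes is at most $\eps/4$. Together with \eqref{eq:reduce}, this shows that with probability at least $1-\eps/2$,
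\begin{equation}\label{eq:decode}
\|y\|\le\ell\qquad\text{and}\qquad\#\{p\in\Pp:\pi_p(y)=z_p\}\ge8c\ell .
\end{equation}

{\bf Step IV: decoding.}
Given $(z_p)$, at most one element of $L$ satisfies \eqref{eq:decode}. Indeed, two such elements $y,y'$ agree modulo at least $6c\ell$ primes, while $\|y^{-1}y'\|\le2\ell$. So $y=y'$ by \eqref{eq:primes}. The required function of $NZ_m$ returns this element if it exists, and $1$ otherwise.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Take $t\in\mathcal S$ large, and combine Lemmas~\ref{lem:vfree}, \ref{lem:upper}, \ref{lem:lower} and~\ref{lem:criterion}.
\end{proof}

\subsection{Full realization}\label{sec:full}

Let $G$ be any finitely generated group, and let $\mu$ be generating with finite first moment. Call a normal subgroup $C\lhd G$ of \define{free type} if $C=\core_G(K)$, where $K$ is normal in a finite index subgroup $R$ and $R/K$ is virtually free.

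\begin{lemma}\label{lem:split}
Let $C$ be of free type and let $\delta>0$. There are subgroups $C_1,\ldots,C_s$ of free type, all containing $C$, such that $h(C_i)<\delta$ for all $i$ and $h(C_1\cap\cdots\cap C_s)>h(C)-\delta$.
\end{lemma}

\begin{proof}
Let $K$ and $R$ be as in the definition. If $R/K$ is virtually cyclic, then $h(C)=0$ by \eqref{eq:core2}, and we take $s=1$ and $C_1=C$. Otherwise, after shrinking $R$, the group $R/K$ is free of finite rank at least $2$.

We next produce a centered homomorphism to $\Z$. Map $R/K$ onto the infinite dihedral group of maps $x\mapsto\pm x+i$, $i\in\Z$. Let $R'\le R$ be the preimage of the translations, and let $\chi:R'/K\to\Z$ give the amount of translation. Write the image of the $m$-th step of the $\mu_R$-walk as $x\mapsto e_mx+x_m$. Let $T$ be the return time of this walk to $R'$, so that $\E T=2$. The pair $(e_m,x_m)$ is independent of the earlier steps, which determine the event $\{T\ge m\}$. Hence the mean of $\chi$ under $\mu_{R'}$ is
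$$\E\sum_{m=1}^Te_1\cdots e_{m-1}x_m=\E x_1\cdot\E\sum_{m=1}^Te_1\cdots e_{m-1}=\E x_1\cdot\E[1-(T-1)]=0 .$$

Apply Proposition~\ref{prop:split} to $(R'/K,\bar\mu_{R'})$. Let $K_1,\ldots,K_s\lhd R'$ be the preimages of the resulting subgroups, and let $C_i=\core_G(K_i)$. The two entropy bounds follow from \eqref{eq:core2} and \eqref{eq:core}.
\end{proof}

\begin{prop}\label{prop:chain}
Let $h_*$ be the supremum of $h(C)$ over all $C\lhd G$ of free type. There are normal subgroups $N_\alpha$, decreasing in $\alpha\in[0,h_*)$, with $h(N_\alpha)=\alpha$.
\end{prop}

\begin{proof}
We build a sequence of infinite lists of subgroups of free type. List $0$ is a sequence $C^1,C^2,\ldots$ with $h(C^i)\to h_*$; repetitions are allowed. List $j$ is obtained from list $j-1$ by replacing each entry, in place, with a finite family given by Lemma~\ref{lem:split}. We call the members of this family the children of the entry. We choose the values of $\delta$ so small that, for $j\ge1$:
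\begin{enumerate}
\item every entry $C$ of list $j$ has $h(C)<1/j$;
\item for each $i$, the intersection $C$ of the descendants of $C^i$ in list $j$ satisfies $h(C)>h(C^i)-1/i$.
\end{enumerate}
Condition (2) can be maintained because $C^i$ has finitely many descendants in each list, and by \eqref{eq:sub}, each replacement lowers the entropy of their intersection by less than its $\delta$.

A \define{cut} is a finite initial segment of one of the lists. We identify it with the initial segments formed by its descendants in later lists. Any two cuts are then comparable. For a cut $c$ and large $j$, let $N(c,j)$ be the intersection of its entries in list $j$, with $N(\emptyset,j)=G$. Since children contain their parent, $N(c,j)$ increases with $j$. Let $N(c)=\bigcup_jN(c,j)$. These normal subgroups form a chain, and $h(N(c))=\lim_jh(N(c,j))$ by \eqref{eq:chain}.

The empty cut has $h(N(c))=0$. By (2), the cut $(C^1,\ldots,C^i)$ has $h(N(c))\ge h(C^i)-1/i$. Suppose that $c'$ is obtained from $c$ by adding one entry $C$ of list $j$. Then $N(c)\cap C\le N(c')\le N(c)$. By \eqref{eq:sub} and (1),
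$$h(N(c))\le h(N(c'))\le h(N(c))+1/j .$$
It follows that the numbers $h(N(c))$ are dense in $[0,h_*]$. For $\alpha<h_*$ put
$$N_\alpha=\bigcup\{N(c):h(N(c))>\alpha\}.$$
This family decreases in $\alpha$, and $h(N_\alpha)=\alpha$ by \eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
In a virtually free group the trivial subgroup is of free type, so $h_*=\rwe(G,\mu)$. Use Proposition~\ref{prop:chain} for $\alpha<h_*$, and take $N_{h_*}=\{1\}$.
\end{proof}

\begin{remark}
If some finite index subgroup of $G$ maps onto $\F_2$, then $h_*>0$ by Lemma~\ref{lem:abramov}. So for all such finitely generated groups, and all generating $\mu$ with finite first moment, $\Nn(G,\mu)$ contains an interval $[0,c]$ with $c>0$.
\end{remark}

\begin{remark}\label{rem:open}
The first moment is used to find a recurrent walk on the levels, and to bound the number of letters written. We do not know whether $\Nn(\F_r,\mu)$ is full for every generating $\mu$ of finite entropy. In that generality we do not even know whether it contains arbitrarily small positive numbers. A closely related question is raised in \cite{TZ}.
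\end{remark}

\section{Cubulated hyperbolic groups}

\subsection{An action on a tree}

Let $G$ be a non-elementary hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $Y$ of dimension $d$. We use the following results.
\begin{itemize}
\item (Agol \cite{Agol}.) Some torsion-free subgroup $\Gamma\le G$ of finite index has a special quotient $\Gamma\backslash Y$. In particular, we may assume that the hyperplanes of $\Gamma\backslash Y$ are embedded and two-sided.
\item (Haglund--Wise \cite[Theorem 7.3 and its proof]{HW}.) Every quasiconvex subgroup of $\Gamma$ is a retract of a finite index subgroup. It is also separable, that is, an intersection of finite index subgroups.
\item (Gitik--Mitra--Rips--Sageev \cite{GMRS}.) For a quasiconvex $B\le\Gamma$ there is $s$ such that $\bigcap_{i=1}^sg_iBg_i^{-1}$ is finite whenever the cosets $g_1B,\ldots,g_sB$ are distinct.
\end{itemize}

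\begin{lemma}\label{lem:tree}
The group $\Gamma$ acts without inversions on a countable tree $\Tt$ so that:
\begin{enumerate}
\item the orbits are unbounded, and long segments have trivial pointwise stabilizer;
\item the edge stabilizers are quasiconvex, and are cubulated in dimension less than $d$;
\item every finite set of edges injects into $R\backslash\Tt$ for some $R\lhd\Gamma$ of finite index;
\item $\pi_1(R_1\backslash\Tt)$ is non-abelian for some $R_1\lhd\Gamma$ of finite index.
\end{enumerate}
\end{lemma}

\begin{proof}
The lifts to $Y$ of a hyperplane of $\Gamma\backslash Y$ are disjoint. They define a dual tree, on which $\Gamma$ acts without inversions and with one orbit of edges. There are finitely many such trees, and the combinatorial distance between vertices of $Y$ is the sum of the corresponding distances in them. So one of the trees has unbounded orbits. Call it $\Tt$.

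Its edge stabilizers act properly and cocompactly on hyperplanes. Hyperplanes are convex, and are CAT(0) cube complexes of smaller dimension. This gives (2). The third result above then gives (1), since $\Gamma$ is torsion-free. Separability of the edge stabilizers gives (3).

A tree with one orbit of edges and unbounded orbits has no leaves. By (1), and since $\Gamma$ is not virtually cyclic, $\Tt$ is not a line. Hence both endpoints of an edge have degree at least $2$, and one of them has degree at least $3$. Choose that many edges at these two vertices, and apply (3) to obtain $R_1$. Since $R_1$ is normal, all vertices of the finite graph $R_1\backslash\Tt$ have degree at least $2$, and some have degree at least $3$. Its Euler characteristic is negative, which gives (4).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cube}}

\begin{proof}[Proof for measures of finite entropy]
We show by induction on $d$ that every hyperbolic group $G$ cubulated in dimension $d$ is interpolating. Elementary groups, and in particular the case $d=0$, are covered by Proposition~\ref{prop:interp}(1). So let $G$ be non-elementary, and take $\Gamma,\Tt,R_1$ as in Lemma~\ref{lem:tree}.

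Choose an edge $e$ whose image $\bar e$ in $R_1\backslash\Tt$ is non-separating, and let $B$ be its stabilizer in $R_1$. Then $B$ is quasiconvex, hence hyperbolic, and it is interpolating by induction. By the theorem of Haglund and Wise, some finite index subgroup $R\le R_1$ contains $B$ and retracts onto it.

The image of $e$ in $R\backslash\Tt$ is still non-separating. To see this, take a closed path in $R_1\backslash\Tt$ that starts with $\bar e$ and crosses it only once. Lift it to a path in $\Tt$ that starts with $e$ and runs from a vertex $v$ to $gv$, where $g\in R_1$. Choose $s\ge1$ with $g^s\in R$. The translates of this path by $1,g,\ldots,g^{s-1}$ project to a closed path in $R\backslash\Tt$. This closed path crosses the image of $e$ at least once, and always in the same direction, which is impossible for a separating edge.

By Bass--Serre theory, $R$ is an HNN extension over $B$. It is also non-elementary hyperbolic. By Proposition~\ref{prop:interp}, $R$ is interpolating, and so is $G$.
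\end{proof}

\begin{proof}[Proof for measures with finite first moment]
We may assume that $G$ is non-elementary. By Proposition~\ref{prop:chain}, it suffices to show that $h_*=\rwe(G,\mu)$.

For $R\lhd\Gamma$ of finite index, let $R^*\lhd\Gamma$ be generated by the stabilizers in $R$ of the vertices of $\Tt$. Then $R^*\backslash\Tt$ is a tree, on which the free group $R/R^*\cong\pi_1(R\backslash\Tt)$ acts freely \cite[I.5.4]{Serre}. In particular, $\core_G(R^*)$ is of free type. By \eqref{eq:core}, it is enough to find $R$ with $h_\Gamma(R^*)$ arbitrarily close to $\rwe(\Gamma,\mu_\Gamma)$.

From now on $(Z_m)$ is the $\mu_\Gamma$-walk. Theorem~\ref{thm:boundary} applies to the action on $\Tt$. Identify the limit point $\xi$ with the indicator function of the set of edges of the ray $[o,\xi)$. This makes $\xi$ a point of a countable product of copies of $\{0,1\}$. By Lemma~\ref{lem:criterion}, it suffices to prove the following. Given a finite set of edges $E_0$ and $\eps>0$, there is $R$ such that for all large $m$, some function of $R^*Z_m$ equals $\xi|_{E_0}$ with probability at least $1-\eps$.

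Say that step $m$ crosses the edges of $[Z_{m-1}o,Z_mo]$. The group $\Gamma/R_1^*$ is non-amenable, so the projected walk is transient, and its Green function is bounded by a constant $C$. This group acts on $R_1^*\backslash\Tt$ with stabilizers of size at most $[\Gamma:R_1]$. So for each edge $e$, the expected number of steps that cross an edge of $R_1^*e$ is at most
$$C\,[\Gamma:R_1]\,\E\,d(o,U_1o)<\infty .$$
We can therefore choose $k$, and then a finite set of edges $E_1\supset E_0$, such that the following event has probability at least $1-\eps$: no step after time $k$ crosses an edge of $R_1^*E_0$, and the first $k$ steps cross only edges of $E_1$. By Lemma~\ref{lem:tree}(3), there is $R\le R_1$, normal and of finite index in $\Gamma$, such that $E_1$ injects into $R\backslash\Tt$.

For $e\in E_0$, consider the parity of the total number of crossings of edges of $R^*e$ in the first $m$ steps. It is a function of $R^*Z_m$, since it records whether the image of $e$ separates the images of $o$ and $Z_mo$ in the tree $R^*\backslash\Tt$. On the event above, the only edge of $R^*e$ that can ever be crossed is $e$, and it is not crossed after time $k$. So for $m\ge k$, the parity is odd exactly when $e$ lies on $[o,\xi)$.
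\end{proof}

\end{document}
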